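\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\newtheorem{notation}[prop]{Notation}
\newtheorem{convention}[prop]{Convention}
\newtheorem{example}[prop]{Example}
\newtheorem{remark}[prop]{Remark}
\newcommand{\nc}{\newcommand}
\nc{\lag}{\mathsf{Lag}}\nc{\Cob}{\mathrm{Cob}}
\nc{\sk}{\operatorname{sk}}\nc{\ho}{\operatorname{ho}}
\nc{\id}{\operatorname{id}}\nc{\Tw}{\operatorname{Tw}}
\nc{\del}{\partial}
\nc{\ff}{\mathfrak f}\nc{\fg}{\mathfrak g}\nc{\fu}{\mathfrak u}
\nc{\cC}{\mathcal C}\nc{\cF}{\mathcal F}\nc{\cL}{\mathcal L}\nc{\cW}{\mathcal W}
\nc{\CC}{\mathbb C}\nc{\DD}{\mathbb D}\nc{\HH}{\mathbb H}
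\nc{\RR}{\mathbb R}\nc{\ZZ}{\mathbb Z}

\title{Lagrangian cobordisms compute wrapped Floer cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in any Liouville manifold with $2c_1=0$, and for any stop, the spectrum of Lagrangian cobordisms between two branes computes their wrapped Floer cohomology once its coefficients are changed to $\ZZ$. This establishes the conjecture of Nadler and Tanaka at the level of cohomology categories. The manifold need not be Weinstein, and it need not admit a stable polarization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The question behind this paper is whether Floer cohomology can be recovered from embedded Lagrangians alone.

Let $M$ be a Liouville manifold with a stop $\ff$. Nadler and Tanaka~\cite{NT} built a stable $\infty$-category $\lag(M,\ff)$ whose objects are branes in $M\times T^*\RR^n$ and whose morphisms are Lagrangian cobordisms. Tanaka showed that it shares many features with the wrapped Fukaya category $\cW(M,\ff)$. Surgeries give exact sequences~\cite{T-surgery}, cocores generate when $M$ is Weinstein~\cite{T-generation}, and cobordisms act on Floer complexes~\cite{T-pairing,T-exact}. In particular, the ring spectrum $\cL$ of endomorphisms of the point in $\lag(pt)$ maps to $\ZZ$. All of this work is directed at the conjecture
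\begin{equation}\label{eqn.conjecture}
\lag(M,\ff)\otimes_{\cL}\ZZ\simeq\cW(M,\ff)
\end{equation}
of~\cite{NT}, which is stated for all Liouville manifolds in~\cite[Conjecture~1]{T-generation}.

The results just listed construct particular cobordisms, or distinguish them. To prove~\eqref{eqn.conjecture} one must account for \emph{all} cobordisms, however complicated their topology. We prove:

\begin{theorem}\label{theorem.main}
Let $M$ be a Liouville manifold with $2c_1(TM)=0$, and let $\ff\subset\del_\infty M$ be any closed subset. For all objects $K,L$ of $\lag(M,\ff)$ there is an isomorphism
\[
\pi_{-*}\big(\hom_{\lag(M,\ff)}(K,L)\otimes_{\cL}\ZZ\big)\;\cong\;HW^*(K,L),
\]
compatible with composition. The right side is partially wrapped Floer cohomology, computed in any $M\times T^*\RR^n$ containing $K$ and $L$.
\end{theorem}

\begin{corollary}\label{cor.weinstein}
Suppose that $M$ is Weinstein, that $\ff$ is mostly Legendrian, and that the cocores are properly embedded and avoid $\ff$. Then the graded category whose morphisms are the left side of Theorem~\ref{theorem.main} is equivalent to a full subcategory of $H^*\Tw\cW(M,\ff)$ containing every object of $\cW(M,\ff)$.
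\end{corollary}

\begin{proof}
By~\cite[Theorems~1.5 and~1.13]{GPS2}, stabilization embeds $\cW(M,\ff)$ fully faithfully in the partially wrapped category of $M\times T^*\RR^n$, and the image generates.
\end{proof}

\begin{remark}[Scope]
To read~\eqref{eqn.conjecture} as an equivalence of $\infty$-categories, one needs an $E_\infty$ structure on $\cL$ and a coherent $\cL$-linear structure on $\lag(M,\ff)$. We do not construct these, and we do not compute $\cL$. Theorem~\ref{theorem.main} uses only the $\cL$-module structure on each mapping spectrum. Also, for arbitrary stops the right side of~\eqref{eqn.conjecture} has to include branes in $M\times T^*\RR^n$, as it does in the theorem. See Section~\ref{section.last} for both points.
\end{remark}

Biran and Cornea~\cite{BC1,BC2} showed that cobordisms produce Floer classes. The theorem gives a converse.

\begin{corollary}\label{cor.realize}
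Every class in $HW^*(K,L)$ is the image of a Floer class of some brane $C\subset T^*\RR^N$ under an embedded Lagrangian cobordism from $K\times C$ to $L$. If $HW^*(K,L)\neq0$, then some cobordism from $K$ to a shift of $L$ is not null-homotopic.
\end{corollary}

\begin{proof}
The first claim restates surjectivity in the terms of Section~\ref{section.coefficients}. For the second, a spectrum with nonzero base change is nonzero.
\end{proof}

The main geometric step says that cobordisms between small disks gain nothing from the ambient manifold. Neither its statement nor its proof involves holomorphic curves.

\begin{theorem}\label{theorem.local}
Let $W$ be a Liouville manifold of dimension at least four with $2c_1=0$. Let $\fu\subset\del_\infty W$ be a standard Legendrian unknot in a Darboux ball, and let $D$ be its linking disk. Then the functor $\lag(pt)\to\lag(W,\fu)$, $C\mapsto D\times C$, is fully faithful.
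\end{theorem}

\begin{remark}
The Floer-theoretic analogue is immediate, since the relevant complex has one generator. A cobordism from $D$ to itself, however, may run all over $W$, and there is no evident way to cut it off while keeping it embedded and conical. So we move the entire cobordism into Euclidean space. We first pull it back to the frame bundle of $W$, which removes the tangential obstruction, and then re-embed. The work lies in showing that neither operation loses information.
\end{remark}

\begin{remark}[Earlier work]
Embedding a Liouville manifold in high codimension is an idea of Shende~\cite{Shende}. Nadler and Shende~\cite{NS} remove the need for a polarization by passing to an auxiliary bundle, and doubled Legendrians come from Guillermou~\cite{Guillermou}. Those works concern sheaves; Section~\ref{section.local} carries out related operations on embedded cobordisms. Our manipulations of stops follow Ganatra, Pardon and Shende~\cite{GPS2}, as does~\cite{T-generation}. The functor of Section~\ref{section.floer} is a partially wrapped version of the pairing in~\cite{T-pairing,T-exact}, which uses the same test curves as~\cite{BC1,BC2}.

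For comparison, the sheaf-theoretic description of $\cW$ in~\cite{GPS3} assumes a Weinstein structure and a stable polarization. Without a polarization, the Floer algebra of a brane need not lift to the sphere spectrum at all~\cite{Ward}. Theorem~\ref{theorem.main} covers such examples.
\end{remark}

\subsection{Notation and conventions}

We write $E=\RR$ for a stabilizing direction and $F=\RR$ for a direction in which cobordisms run. Their cotangent coordinates are $(q,p)$, with Liouville form $p\,dq$. The group of morphisms in $\ho\lag$ is $[K,L]$, or $[K,L]_\ff$ when the stop matters. A Legendrian isotopy is \emph{positive} if the contact form is positive on its velocity, and \emph{negative} if the form is negative on it.

\section{Geometric preliminaries}

\subsection{Liouville manifolds and stops}

Every Liouville manifold $(W,\theta)$ is the completion of a compact domain and carries a trivialization of $(\det_\CC TW)^{\otimes2}$. Isomorphisms of tangent bundles, stable or not, are required to respect these trivializations up to a chosen homotopy. We write $\phi_s$ for the Liouville flow and $\sk(W)$ for the skeleton.

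A \emph{stop} is a closed subset $\ff\subset\del_\infty W$. Let $\Lambda_\ff$ be the union of $\sk(W)$ with the flow lines ending on $\ff$. Products are stopped so that these sets multiply. A \emph{wrapping Hamiltonian} for $\ff$ is a function $H\geq0$ which is linear at infinity and vanishes near $\Lambda_\ff\cup\ff$.

At a Legendrian point of a stop there is a small Lagrangian \emph{linking disk}. Its boundary is a standard unknot linking the stop, and up to isotopy it depends only on the component of the Legendrian~\cite[\S3]{GPS2}.

\subsection{Contactizations}\label{section.contactization}

Give $\CC$ the radial Liouville form and stop it at the ends of $\ell=i\RR$. The open upper half-plane $\HH$ is the symplectization of a line $\RR_t$, which we parametrize so that $\ell\cap\HH=\{t=0\}$. For a Liouville manifold $X$ we then have
\[
X\times\HH=S(X\times\RR),\qquad\text{with Liouville form }\tau(dt+\theta),\quad\tau>0.
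\]
Fix an arc $\Upsilon\subset\HH$ with conical ends which crosses $\ell$ once. It is a linking disk in $\CC$.

The contact isotopy
\begin{equation}\label{eqn.contraction}
\delta_s(x,t)=(\phi_{-s}(x),e^{-s}t),\qquad s\geq0,
\end{equation}
carries any compact subset of $X\times\RR$ into any neighborhood of $\sk(X)\times\{0\}$.

\subsection{Branes and rounding}

A \emph{brane} is a properly embedded exact Lagrangian with a grading, a Pin structure, and a primitive that vanishes near infinity, as in~\cite{T-generation}. In a symplectization $SY$ we also require that it project into a compact subset of $Y$ and stay away from the negative end.

Products of branes are conical only ``in the product''~\cite[\S2.4]{T-surgery}. We recall the usual remedy; compare~\cite[\S7]{GPS2}.

\begin{convention}[Rounding]\label{conv.rounding}
Let $Q$ be an exact Lagrangian in a product whose factors have radial coordinates $r_i$. Suppose its primitive extends to a bounded function $h$ with each Poisson bracket $\{h,r_i\}$ bounded. This holds for every non-conical Lagrangian below. For a product of branes, take $h$ to be the sum of compactly supported extensions of the two primitives.

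Let $\chi$ be a cutoff function, homogeneous of degree zero at infinity and equal to $1$ near the end of $Q$. On the face $r_i=R$ of the domain $\{r_j\le R\text{ for all }j\}$, the Liouville field of $\theta-s\,d(\chi h)$, $s\in[0,1]$, increases $r_i$ at the rate $R+O(1)$. So for large $R$ these forms are a Liouville homotopy, at the end of which $Q$ has Legendrian boundary. Moser's argument turns $Q$ into a brane for $\theta$, called its \emph{rounding}.

The choices are convex, and they can be made constant along collars. If $Q$ misses a closed invariant set at infinity, we take $\chi=0$ near that set, and the rounding misses it at infinity too. Likewise, taking $h=0$ over the lower half-plane shows that the rounding of $Q\times\Upsilon$ is a brane in $S(X\times\RR)$. We round without further mention.
\end{convention}

\section{Lagrangian cobordism preliminaries}

\subsection{The homotopy category}

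Let $W$ be a Liouville manifold or a symplectization, with a stop $\ff$. An object of $\lag(W,\ff)$ is a brane in some $W\times T^*E^n$ which is bounded in $q_E$ and misses $\Lambda_\ff\times E^n$ at infinity. It is identified with its product with $T^*_0E$.

A morphism is a brane $Q\subset W\times T^*E^n\times T^*F$, collared by its source for $q_1\ll0$ and by its target for $q_1\gg0$. A homotopy is a brane over $F^2$, collared by two morphisms in the $q_2$ direction and by their source and target in the $q_1$ direction. Both must be \emph{non-characteristic}: for some constant $\kappa$ and some wrapping Hamiltonian $H$,
\begin{equation}\label{eqn.nc}
p_1\geq-\kappa(1+|p_E|)-H(x)\qquad\text{on }Q,
\end{equation}
where $x$ is the $W$ coordinate. We call $Q$ \emph{positive} if one can take $H=0$. A positive cobordism is a morphism for every stop that its ends avoid.

In~\cite{NT,T-pairing} the condition is that $Q$ stay outside a neighborhood of $\Lambda_\ff\times E^n$ where $p_1\ll0$. For conical $Q$ this is equivalent to~\eqref{eqn.nc} by homogeneity. Note that~\eqref{eqn.nc} is unaffected by compactly supported changes of $\theta$, so the category is invariant under Liouville deformations.

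\begin{notation}[Shears]\label{notation.shear}
Let $Q$ be collared outside $0\leq q_1\leq1$. Choose a nondecreasing $\nu:\RR\to\RR$, locally constant outside a compact set, with $\nu'\geq1$ on $[0,1]$. Given a Hamiltonian $H\ge0$, let $\varphi^s$ be the flow of the vector field $v$ with $\iota_v\omega=dH$. Where $H>0$ at infinity, this flow is negative. The \emph{shear} $Q^H$ is the image of $Q$ under the symplectomorphism
\[
(x,q_1,p_1)\mapsto\big(\varphi^{\nu(q_1)}(x),\,q_1,\,p_1+\nu'(q_1)H(x)\big).
\]
We normalize $\nu$ to vanish at one end, so that only the source or only the target moves.
\end{notation}

\begin{remark}\label{remark.open}
Shear by a small Hamiltonian which is positive at infinity in all directions other than $T^*F_1$. The result misses the closed set $\Lambda_\ff\times\{p_E=0,\ p_1\leq0\}$ at infinity. Conversely, a brane missing this set at infinity satisfies~\eqref{eqn.nc}, by compactness. So we can round without losing~\eqref{eqn.nc}.
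\end{remark}

\subsection{Results we import}

We use the following without proof.

\begin{enumerate}[(L1)]
\item $\lag(W,\ff)$ is stable. The kernel of $Q$ is obtained by turning both ends of $Q$ downward and regarding $F$ as a stabilizing direction. The loop functor shifts gradings. A brane missing a neighborhood of $\Lambda_\ff\times E^n$ is zero~\cite{NT}.
\item The suspension of a Hamiltonian isotopy of objects which avoids the stop at infinity is an equivalence~\cite[\S3.3]{T-surgery}.
\item The point generates $\lag(pt)$, which is therefore the category of finite $\cL$-modules. Products of branes give an action of $\ho\lag(pt)$ on $\ho\lag(W,\ff)$ that is exact in each variable~\cite[Theorems~4 and~5]{T-generation}.
\item Regarding $\CC$ as a copy of $T^*E$, with zero section $\ell$, gives an equivalence $\lag((W,\ff)\times\CC)\to\lag(W,\ff)$. It matches linking disks, and its inverse is the product with an arc crossing $\ell$ once~\cite[\S\S2.1 and~3]{T-generation}.
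\item If a brane passes once, transversally, through a Legendrian point of the stop, then the branes before and after fit into an exact sequence with a shift of the linking disk.
\end{enumerate}

Statement (L5) is the inductive step of~\cite[\S3]{T-generation}. The crossing attaches a linking disk at infinity~\cite[Proposition~1.11]{GPS2}. Up to an exact handle at infinity, which does not change the object, this is a Polterovich surgery, so~\cite[Theorem~1.1]{T-surgery} applies. That step takes place near the crossing and does not use a Weinstein structure.

We also use (L1)--(L4) for symplectizations, which are conical open sets in the sense of~\cite{NT}. The constructions behind these four statements do not leave such a set.

\subsection{Recognizing natural equivalences}

\begin{lemma}\label{lemma.criteria}
\begin{enumerate}
\item If $Q$ satisfies~\eqref{eqn.nc} for both $p_1$ and $-p_1$, it is an equivalence.
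\item A brane collared over a square, and satisfying~\eqref{eqn.nc} for both $p_1$ and $p_2$, gives a commutative square in $\ho\lag$.
\item If $Q_s:K_s\to L_s$ is an isotopy through morphisms, then the suspensions of $K_s$ and $L_s$ intertwine $Q_0$ and $Q_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The mirror image of $Q$ is a morphism. Spinning $Q$ through a half turn about a point in either collar gives homotopies from the two composites to the identities. On these the $F$-momenta are bounded by a multiple of the original $|p_1|$.

(2) Sweep the square by paths from one corner to the opposite corner, along which both coordinates are nondecreasing. The momentum along such a path is a nonnegative combination of $p_1$ and $p_2$.

(3) Attaching the partial suspensions to $Q_s$ gives an isotopy with fixed ends. Its suspension is a homotopy.
\end{proof}

\section{Wrapping a cobordism}

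\subsection{Making a cobordism positive}

\begin{lemma}\label{lemma.shear}
Let $Q$ be a morphism or a homotopy for $\ff$, and let $H$ be a wrapping Hamiltonian for $\ff$.
\begin{enumerate}
\item If $H$ is at least the Hamiltonian in~\eqref{eqn.nc}, then $Q^H$ is positive.
\item For a morphism $Q$, the shear $Q^H$ is homotopic to the composite of $Q$ with the suspension of the flow of its moving end. If $Q$ is positive, so is this homotopy.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $[0,1]$ the shear adds at least $H(x)$ to $p_1$. Elsewhere $p_1$ starts at zero and does not decrease. This proves (1).

For (2), deform $\nu$ linearly to a nondecreasing function with the same limits whose derivative is supported in the collar of the moving end. Each intermediate shear is the identity near $\Lambda_\ff$ and does not decrease $p_1$. So it preserves both~\eqref{eqn.nc} and positivity. Now take the suspension of this isotopy.
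\end{proof}

\subsection{Changing the stop}

\begin{defn}
Let $\ff\subset\fg$ be stops. A brane $K\subset W$ is \emph{stopped in front} if there is a positive isotopy $K_t$, $0\leq t\leq1$, starting at $K$, such that the $\del_\infty K_t$ sweep out an embedded strip, avoid $\fg$ for $t<1$, and satisfy $\del_\infty K_1\subset\ff$. Using a negative isotopy, we define \emph{stopped behind}.
\end{defn}

\begin{prop}\label{prop.change}
Let $K,L\subset W$ avoid $\fg$. If $K$ is stopped in front, or $L$ is stopped behind, then
\[
[K\times C,L]_\fg\to[K\times C,L]_\ff
\]
is bijective for every $C\in\lag(pt)$.
\end{prop}

\begin{proof}
By (L3) and the five lemma, we may take $C$ to be a shift of the point. We treat $K$; for $L$, move the other end.

Choose a contact form that restricts to $dt$ on the strip. Call a Hamiltonian \emph{adapted} if the corresponding contact Hamiltonian depends only on $t$ along the strip. Its flow then carries the Legendrians $\del_\infty K_t$ to one another.

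Every wrapping Hamiltonian, for $\ff$ or for $\fg$, vanishes near the end $t=1$ of the strip, and the rest of the strip misses $\fg$. So it is dominated by an adapted wrapping Hamiltonian for the same stop. The positive flow of the latter never reaches $t=1$. Hence its suspension is an equivalence for both stops, by (L2).

Let $Q$ be an $\ff$-morphism. Shear its source by a large adapted $H$. By Lemma~\ref{lemma.shear}, the result is positive, so it is a $\fg$-morphism, and it represents $Q$ composed with a $\fg$-equivalence. This proves surjectivity.

Now let $Q_0,Q_1$ be $\fg$-morphisms that are $\ff$-homotopic. After shearing by an adapted wrapping Hamiltonian for $\fg$, we may assume that both are positive. Shear an $\ff$-homotopy between them by a large adapted $H$ for $\ff$. We obtain a positive homotopy from $Q_0^H$ to $Q_1^H$. By Lemma~\ref{lemma.shear}(2), each $Q_i^H$ is $\fg$-homotopic to $Q_i$ composed with one and the same $\fg$-equivalence. So $Q_0$ and $Q_1$ are $\fg$-homotopic.
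\end{proof}

\section{The Floer class associated to a cobordism}\label{section.floer}

All Floer complexes in this section are morphism complexes in the partially wrapped categories of~\cite{GPS1,GPS2}. We use two results from there.

\begin{enumerate}[(W1)]
\item $HW^*(K,L)$ is the colimit of $HF^*$ over positive wrappings of $K$, and also over negative wrappings of $L$. A wrapping that converges into the stop is cofinal.
\item Products of branes define a fully faithful K\"unneth functor, and products of cofinal wrappings are cofinal. See~\cite[Theorem~1.5]{GPS2} and its proof.
\end{enumerate}

By (W2), stabilization does not change $HW^*$. Let $H^*\cW^\diamond(W,\ff)$ be the resulting category on the objects of $\lag(W,\ff)$.

\begin{prop}\label{prop.functor}
There is a functor $\Phi:\ho\lag(W,\ff)\to H^0\cW^\diamond(W,\ff)$ which is the identity on objects, commutes with shifts, and has the following properties.
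\begin{enumerate}[(a)]
\item It sends exact sequences to distinguished triangles.
\item It commutes with shrinking the stop and with the equivalence (L4).
\item For an object $C$ and a morphism $\beta$ of $\lag(pt)$, we have $\Phi(Q\times C)=\Phi(Q)\times1_C$ and $\Phi(K\times\beta)=1_K\times\Phi(\beta)$.
\item Suppose a negative isotopy meets the stop at only finitely many interior times. Then $\Phi$ sends its suspension to its continuation element, up to a sign on each component.
\end{enumerate}
\end{prop}

\subsection{Testing against arcs}

Let $V$ be a stabilization of $(W,\ff)$, and let $Q\subset V\times T^*F$ be a morphism from $K$ to $L$, positioned as in Remark~\ref{remark.open}. Consider finitely many intervals $I=(a,b)$ such that $Q$ is collared near their endpoints. For each, put stops on $T^*F$ at $(a,-\infty)$ and $(b,+\infty)$. Turn the ends of $Q$ downward, outside all the intervals. Then $Q$ is an object for the product stop.

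Positive wrapping in $T^*F$ moves upper ends to the right and lower ends to the left. Let $\gamma_I$ be an arc over $I$ whose ends lie just before the two stops belonging to $I$. Define a module over $\cW(V)$ by
\[
\cF_Q(I)=CW^*(-\times\gamma_I,\,Q).
\]
By (W1) and (W2), it does not depend on the other stops. If $I\subset I'$, then $\gamma_{I'}$ is a wrapping of $\gamma_I$, and the continuation element gives a map $\cF_Q(I)\to\cF_Q(I')$. These maps compose.

\begin{lemma}\label{lemma.arcs}
\begin{enumerate}
\item The modules $\cF_Q(J)$ for $J\subset I$, and the maps between them, depend only on the part of $Q$ over a neighborhood of $\bar I$. If $Q$ is collared by $N$ there, then $\cF_Q(I)\simeq CW^*(-,N)$.
\item For $a'<a$, the map $\cF_Q(a,b)\to\cF_Q(a',b)$ is an equivalence.
\item If $(a,b)$ lies in the left collar and $b'$ in the right collar, the fiber of $\cF_Q(a,b)\to\cF_Q(a,b')$ is $CW^*(-\times T^*_0E,\ker Q)$.
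\end{enumerate}
\end{lemma}

\begin{proof}
(1) The wrappings of a test object $T\times\gamma_J$ stay over $I$. Take a wall $V\times T^*_qF$ in each collar just outside $I$. Use almost complex structures for which the projection to the plane is holomorphic near the walls, as at the boundary of a Liouville sector~\cite{GPS1}.

The only boundary condition that reaches a wall is $Q$. It projects to the zero section, and the regions on both sides of the zero section are unbounded. By the open mapping theorem, a compact holomorphic polygon with corners over $I$ cannot meet a wall. (This is the argument of~\cite{BC1,T-pairing}.) The first claim follows. For the second, replace $Q$ by the product of $N$ with an arc and apply (W2).

(2) The cone of the continuation element of arcs is an arc $\gamma$ in the lower half-plane which links the stop $(a,-\infty)$. Its wrappings end at $(a,-\infty)$ and $(a',-\infty)$, so they can be kept as low as we like.

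Shear $Q$ by a large wrapping Hamiltonian of $V$. This is an isotopy in the complement of the stop. Afterwards $p_1$ is bounded below on $Q$, and is strictly positive at infinity outside the collars. So $Q$ is disjoint from a cofinal family of wrappings of $T\times\gamma$, and $HW^*(T\times\gamma,Q)=0$.

(3) Now the cone is an arc $\gamma$ in the upper half-plane, whose wrappings end at $(b,+\infty)$ and $(b',+\infty)$. By (W1) and (W2) we may remove every other stop of the plane, including the two ends of the zero section. The plane with these two stops is a copy of $T^*E$ in which $\gamma$ is a fiber. The upper end of $Q$ lies on one side of the two stops. Its lower end and both of its collars lie on the other. This is the brane $\ker Q$ of (L1).
\end{proof}

\subsection{Proof of Proposition~\ref{prop.functor}}

\begin{proof}[Proof of Proposition~\ref{prop.functor}]
Choose intervals $I_0$ and $I_1$ in the left and right collars, with convex hull $I$. By Lemma~\ref{lemma.arcs} we have maps of modules
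\begin{equation}\label{eqn.zigzag}
CW^*(-,K)\simeq\cF_Q(I_0)\longrightarrow\cF_Q(I)\xleftarrow{\ \sim\ }\cF_Q(I_1)\simeq CW^*(-,L).
\end{equation}
By the Yoneda lemma, the composite is given by a class $\Phi(Q)\in HW^0(K,L)$.

The trivial cobordism gives the identity. For a concatenation, choose a third interval in the middle collar. The inclusions among the three intervals and their hulls commute, so $\Phi$ respects composition by Lemma~\ref{lemma.arcs}(1).

For a brane over $F^2$, test against $T\times\gamma_I\times\gamma_J$. Lemma~\ref{lemma.arcs} applies in each variable, with the other plane absorbed into $V$; only part (2) needs~\eqref{eqn.nc}. For a homotopy, let $J$ run from one $q_2$-collar to the other, and form~\eqref{eqn.zigzag} in the first variable. The diagrams~\eqref{eqn.zigzag} of both boundary morphisms map to this one. On the outer terms the maps are identities, since the homotopy is trivial over $I_0$ and $I_1$. So the two morphisms have the same class.

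(a) Lemma~\ref{lemma.arcs}(3) gives a distinguished triangle of modules
\[
\ker Q\to K\xrightarrow{\Phi(Q)}L\to(\ker Q)[1].
\]
If we stabilize $Q$ first, all three modules are representable. The two-variable construction shows that this triangle is natural for commutative squares of cobordisms. Taking $K$ empty shows that $\Phi$ commutes with shifts.

In $\lag$, the maps $\ker Q\to K$ and $\Omega L\to\ker Q$ are induced on kernels by the squares
\[
(K\to L)\longrightarrow(K\to0),\qquad(0\to L)\longrightarrow(K\to L).
\]
So by naturality $\Phi$ sends them to the other two maps of the triangle.

(b), (c) The diagram~\eqref{eqn.zigzag} is built from unit classes in the collars and from continuation elements of arcs. These are preserved by shrinking the stop, by regrouping factors, and by K\"unneth functors. In particular, $\Phi$ does not depend on the stabilization $V$.

(d) By functoriality it suffices to treat a short isotopy from $L_0$ to $L_1$. Continue it very slightly to $L_2$, and let $\Sigma=\del_\infty L_2$. The suspension is positive, so it is a morphism for the stop $\ff\cup\Sigma$. By (W1), for both $\ff\cup\Sigma$ and $\Sigma$ we have
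\[
HW^0(L_0,L_1)=HF^0(L_0,L_1)=H^0(L_0),
\]
with the continuation element corresponding to $1$. For the stop $\Sigma$ the suspension is invertible, so its class is $\pm1$ on each component. Now apply (b).
\end{proof}

\subsection{Changing coefficients}\label{section.coefficients}

For $C\in\lag(pt)$ write $HF^*(C)=HW^*(pt,C)$. Through $\Phi$ this is a homological functor of $C$. It is the cohomology of the exact functor $\Xi$ of~\cite{T-pairing,T-exact}, since $\Xi(Q)$ is defined from the Floer complex of $Q$ with the arc $\gamma$ of Lemma~\ref{lemma.arcs}(3). The ring map $\cL\to\ZZ$ comes from $\Xi$, so $HF^*(C)=\pi_{-*}(C\otimes_\cL\ZZ)$.

\begin{defn}
Let
\[
\Cob^i(K,L;\ZZ)=\varinjlim_{(C,c)}\,[K\times C,L],
\]
where $C\in\ho\lag(pt)$ and $c\in HF^i(C)$. The transition maps are precomposition with $K\times\beta$, for $\beta:C'\to C$ carrying $c'$ to $c$.
\end{defn}

The colimit is filtered because $HF^i$ is homological. Thus every element is represented by one pair $(Q,c)$, and by (L3) the groups $\Cob^*$ form long exact sequences in each variable.

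The $\cL$-module $\hom(K,L)$ represents $C\mapsto[K\times C,L]$. For any $\cL$-module $N$, the natural map $\varinjlim[C,N]\to\pi_{-i}(N\otimes_\cL\ZZ)$ is an isomorphism, since both sides are homological, preserve sums, and agree on finite modules. Hence
\[
\Cob^*(K,L;\ZZ)=\pi_{-*}(\hom(K,L)\otimes_\cL\ZZ).
\]
Composition is given by $(Q',c')\circ(Q,c)=(Q'\circ(Q\times C'),c\times c')$. By Proposition~\ref{prop.functor}(c), the formula
\[
\Theta:\Cob^*(K,L;\ZZ)\to HW^*(K,L),\qquad\Theta(Q,c)=\Phi(Q)\circ(1_K\times c)
\]
is well defined and respects composition.

\begin{defn}
The pair $(K,L)$ is \emph{good} for a stop if $\Theta$ is bijective.
\end{defn}

\begin{lemma}\label{lemma.good}
\begin{enumerate}
\item In each variable, good pairs are closed under equivalences, shifts and cones.
\item Under the hypotheses of Proposition~\ref{prop.change}, $(K,L)$ is good for $\ff$ if and only if it is good for $\fg$.
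\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Proposition~\ref{prop.functor}(a) and the five lemma. In (2), changing the stop is an isomorphism on the source of $\Theta$ by Proposition~\ref{prop.change}, and on the target by (W1).
\end{proof}

\section{Cobordisms between small disks}\label{section.local}

In this section we prove Theorem~\ref{theorem.local}.

\subsection{Marked Liouville manifolds}

\begin{defn}
A \emph{marking} of a Liouville manifold $X$ is a properly embedded Lagrangian $A$, invariant under the Liouville flow, which meets $\sk(X)$ in a single point $x_0$. We set
\[
\cC(X)=\ho\lag\big(S(X\times\RR),\,A\times\{0\}\big).
\]
\end{defn}

Note that this stop contains only one point of the skeleton.

\begin{example}
The point is marked by itself. For a closed based manifold $(B,b_0)$, we mark $T^*B$ by $T^*_{b_0}B$. Products of marked manifolds are marked.

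We mark $\CC^k=T^*\RR^k$ by $\ell^k=T^*_0\RR^k$, and write $(b,y)$ for its base and fiber coordinates. The radial form, $y\,db$, and $-b\,dy$ differ by multiples of $d(b\cdot y)$. So their contactizations are identified, compatibly with the stop, and we use whichever is convenient.
\end{example}

Call an open set $U\subset X$ \emph{inward} if it contains $\sk(X)$ and is preserved by the backward Liouville flow. The contraction~\eqref{eqn.contraction} preserves the stop and $U\times\RR$. It also carries any finite collection of objects, morphisms and homotopies into $S(U\times\RR)$. So by Lemma~\ref{lemma.criteria}(3), we may compute $\cC(X)$ using only branes over $U$. We may also assume that $|t|$ is as small as we like on any finite collection of branes.

\begin{defn}
Let $X,X'$ be marked and of equal dimension. A \emph{marked embedding} $f:X\dashrightarrow X'$ is an exact symplectic embedding of an inward set $U\subset X$, such that $f(x_0)=x_0'$ and $f^{-1}(A')=A\cap U$.
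\end{defn}

Write $f^*\theta'=\theta+dh$ with $h(x_0)=0$. Then $h$ vanishes on the connected set $A\cap U$. So $(x,t)\mapsto(f(x),t-h(x))$ is a contact embedding that matches the stops, and it induces
\[
f_*:\cC(X)\to\cC(X').
\]
We have $(gf)_*\cong g_*f_*$ whenever $gf$ is defined. Embeddings that are isotopic through marked embeddings give isomorphic functors.

\begin{defn}
A functor between such categories is \emph{admissible} if it commutes with products by objects and morphisms of $\lag(pt)$, and sends the linking disk to a shift of the linking disk, up to isomorphism.
\end{defn}

Each $f_*$ is admissible. All the functors below leave the $T^*E$ and $T^*F$ coordinates of a given brane alone, so they satisfy the first condition.

\subsection{Thickening by a doubled Legendrian}\label{section.double}

Let $B$ be parallelized, let $R>0$, and let $\eta:B\to[-1,1]$ have no critical values other than $\pm1$. Define
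\[
\DD(\eta)=\big\{(b,y,t)=\big(b,\,-\tfrac32Rw\,d\eta_b,\,R(1+w^3)\big)\ :\ w^2=\eta(b)\big\}\subset T^*B\times\RR .
\]
Since $2w\,dw=d\eta$, the form $dt+y\,db$ vanishes on $\DD(\eta)$. This is a Legendrian with two sheets over $\{\eta>0\}$, joined along a cusp over $\{\eta=0\}$. Where $\eta=1$, the sheets are copies of the zero section at heights $0$ and $2R$. Its Reeb chords lie over the critical points of $\eta$ in $\{\eta>0\}$, so they all have length $2R$. It is a cooriented hypersurface in $B\times\RR_w$ and has a generating function. This gives it a Pin structure and a grading, which we normalize on the lower sheet.

Let $Q$ be an object, morphism or homotopy for $\cC(X)$, with $|t|<R$ on $Q$. Writing $z$ for its $T^*E$ and $T^*F$ coordinates, set
\[
Q\boxtimes\DD(\eta)=\{(\tau,x,b,y,t+t',z)\ :\ (\tau,x,t,z)\in Q,\ (b,y,t')\in\DD(\eta)\}.
\]
The form $\tau(dt+\theta+y\,db)+p\,dq$ pulls back to the form on $Q$. So this is an exact conical Lagrangian with the same primitive as $Q$. It is embedded, because a double point would require two points of $Q$ whose heights differ by $2R$. Different choices of $R$ give isotopic results.

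Choose $\eta_0:\RR^k\to[-1,1]$ equal to $1$ near the origin and to $-1$ for $|b|\geq1$. Choose $\zeta:F\to[-1,1]$ equal to $-1$ for $q\ll0$ and to $1$ for $q\gg0$. Assume that neither has critical values other than $\pm1$. The same then holds for
\begin{equation}\label{eqn.eta}
\eta(b,q)=1-\tfrac12(1-\eta_0(b))(1-\zeta(q)).
\end{equation}
This function equals $\eta_0$ for $q\ll0$, equals $1$ for $q\gg0$ and for $b$ near $0$, and equals $\zeta(q)$ for $|b|\geq1$. Define
\[
S_k:\cC(X)\to\cC(X\times\CC^k),\qquad S_kQ=Q\boxtimes\DD(\eta_0).
\]
Near the stop, $S_kQ$ is the product of $Q$ with the zero section, so~\eqref{eqn.nc} is preserved. Marked embeddings commute with translation in $t$, so
\begin{equation}\label{eqn.commute}
S_kf_*\cong(f\times\id)_*S_k.
\end{equation}

\begin{lemma}\label{lemma.thicken}
$S_k$ is an admissible equivalence.
\end{lemma}

\begin{proof}
Use the form $-b\,dy$, and put $q_E=-y$ and $p_E=\tau b$. This is the equivalence $\cC(X\times\CC^k)\to\cC(X)$ of (L4). It turns the product with the zero section $\{y=0\}$ into the stabilization $Q\times T^*_0E^k$. It suffices to identify $S_kQ$ naturally with this stabilization.

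For an object $Q$, regard $Q\boxtimes\DD(\eta)$ as a cobordism in the variable $q$, whose momentum is $\tau$ times the corresponding $y$ coordinate. It runs from $S_kQ$ to the union of $Q\times T^*_0E^k$ with its translate by $2R$ in $t$. Its momentum is bounded by a multiple of $\tau$. It vanishes near the stop, since $\eta=1$ there. So the cobordism is an equivalence by Lemma~\ref{lemma.criteria}(1). Applying the construction to a morphism $Q$ gives a square as in Lemma~\ref{lemma.criteria}(2), so the equivalence is natural.

The upper copy lies in $\{t>R\}$, away from the stop and from the lower copy. Multiply it by a curve in $T^*F$ that is horizontal at one end and goes to $p=+\infty$ at the other, and keep the lower copy constant. This is a natural morphism between the lower copy and the union. Its kernel is zero by (L1), so it is an equivalence.
\end{proof}

\subsection{Re-embedding}

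The next lemma is an elementary case of Gromov's $h$-principle. Its proof uses the device of Tischler~\cite{Tischler}.

\begin{lemma}\label{lemma.embed}
Let $X,X'$ be marked and of equal dimension. Let $g_0:X\to X'$ be a smooth map which near $x_0$ is a symplectomorphism of germs $(X,A,x_0)\to(X',A',x_0')$. Suppose $g_0^*TX'$ is stably isomorphic to $TX$. Let $Z\subset X$ be compact, with $Z\cap A\subset\{x_0\}$.

Then for large $m$ there is a marked embedding $g:X\times\CC^m\dashrightarrow X'\times\CC^m$ whose domain contains $Z\times\{0\}$, and such that
\[
g(x,0)=(g_0(x),v(x),u(x))\in X'\times T^*\RR^m .
\]
Here $v^{-1}(0)$ is an arbitrarily small closed ball $O$ about $x_0$, the map $v$ is an injective immersion outside $O$, and $u=0$ near $O$.
\end{lemma}

\begin{proof}
Enlarge $Z$ by adding its backward orbit and the skeleton. It remains compact and meets $A$ only at $x_0$. Work on a Liouville domain $X_0$ with $Z$ in its interior.

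Let $\iota$ embed $X_0$ in a Euclidean space, let $\chi\geq0$ vanish exactly on $O$, and put $v=\chi\cdot(1,\iota)$. Choose a function $h$ so that $\theta-g_0^*\theta'+dh$ vanishes near $O$. Since $v$ is an immersion outside $O$, we can solve
\begin{equation}\label{eqn.solve}
u\cdot dv=\theta-g_0^*\theta'+dh
\end{equation}
with $u=0$ near $O$. Then $(g_0,v,u)$ is an exact symplectic embedding of $X_0$.

Its normal bundle is stably trivial, hence trivial once $m$ is large. The symplectic neighborhood theorem extends the embedding to a neighborhood of $X_0\times\{0\}$, and the extension can be taken equal to $g_0\times\id$ near the base point.

A point of $Z\setminus\{x_0\}$ does not map to the marking $A'\times T^*_0\RR^m$. Indeed, either $v\neq0$ there, or the point lies in $O\setminus A$. So the restriction to a small inward neighborhood of $Z\times\{0\}$ is marked.
\end{proof}

\begin{lemma}\label{lemma.retract}
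Let $f:X\dashrightarrow X'$ be a marked embedding. Suppose there is a based map $g_0:X'\to X$ such that $g_0f$ is based homotopic to the inclusion and $g_0^*TX$ is stably isomorphic to $TX'$. Then $f_*$ is faithful.
\end{lemma}

\begin{proof}
We may assume $g_0=f^{-1}$ near the base point. We may also assume that a homotopy $k_s$ from $g_0f$ to the inclusion is constant on a neighborhood $N$ of $x_0$. Apply Lemma~\ref{lemma.embed} to $g_0$, with $Z=f(\sk(X))$ and $O\subset f(N)$. We obtain $g:X'\times\CC^m\dashrightarrow X\times\CC^m$.

On a small Liouville domain $X_0\times\{0\}$, the composite $g\circ(f\times\id)$ is $(g_0f,vf,uf)$. Deform it through the maps $(k_s,vf,u_s)$, where $u_s$ solves the analogue of~\eqref{eqn.solve}. The solutions $(u,h)$ form an affine space, so we can arrange that $u_0=uf$ and $u_1=0$. Then deform $(\id,vf,0)$ to $(\id,0,0)$ by scaling $vf$.

All these maps are exact symplectic embeddings, equal to the inclusion near $x_0$. As in Lemma~\ref{lemma.embed}, none sends a point of $\sk(X)\setminus\{x_0\}$ to the marking. By the parametric neighborhood theorem, $g\circ(f\times\id)$ is therefore isotopic through marked embeddings to some $\mu$ which fixes $X_0\times\{0\}$ pointwise.

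The inverse germ $\mu^{-1}$ is again a marked embedding, so $\mu_*$ is faithful. By~\eqref{eqn.commute} we have $g_*S_mf_*\cong\mu_*S_m$. The right side is faithful, hence so is $f_*$.
\end{proof}

\subsection{Tubes}

Let $G$ be a compact Lie group, possibly trivial, and let $\pi:P\to X$ be a principal $G$-bundle. Fix a Liouville domain $X_0\subset X$. Trivialize $P$ near the contractible set $A\cap X_0$, and choose a connection form $a$ that is trivial there. Consider
\[
\hat X_0=P|_{X_0}\times\{\xi\in\mathrm{Lie}(G)^*:|\xi|\leq\epsilon\},\qquad\hat\theta=\pi^*\theta+\langle\xi,a\rangle,
\]
where the norm is invariant and $\epsilon$ is small. The moment map $\xi$ scales linearly under the Liouville flow. Along $\xi=0$ the Liouville field projects to that of $X$. So $\hat X_0$ is a Liouville domain with corners, whose skeleton is $P|_{\sk(X)}$.

Near $A$ it is an open part of $X\times T^*G$. We mark its completion $\hat X$ by $A\times T^*_eG$. Its tangent bundle is the sum of $\pi^*TX$ and a trivial bundle.

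Taking preimages in $P=\{\xi=0\}$ defines a functor
\[
\pi^*:\cC(X)\to\cC(\hat X).
\]
Likewise, for a closed parallelized $B$, the product with the zero section defines
\[
Z_B:\cC(X)\to\cC(X\times T^*B).
\]
The fibers are compact in both cases, so no rounding is needed.

\begin{defn}
A \emph{tube} is a fiberwise open embedding $P\times\RR^k\to X\times B$ over $X_0$. We require that it be independent of $x$ near $A$, send $(x_0,e,0)$ to $(x_0,b_0)$, and respect the parallelizations of the fibers up to homotopy.
\end{defn}

The manifold $P\times\RR^k$ is coisotropic in $\hat X\times T^*\RR^k$. Through the tube it is also an open subset of the coisotropic $X\times B\subset X\times T^*B$. Both Liouville forms restrict to $\pi^*\theta$ on it. By the coisotropic neighborhood theorem~\cite{Gotay}, the tube extends to an exact symplectic embedding $\psi$ of
\[
U=\operatorname{int}\hat X_0\times\{|b|<2,\ |y|<\epsilon\},
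\]
after shrinking $\epsilon$. Near $A$ we take $\psi$ to be the cotangent lift of $G\times\RR^k\to B$. Then
\[
\psi:\hat X\times\CC^k\dashrightarrow X\times T^*B
\]
is a marked embedding. For small $\epsilon$ its image meets $X\times B$ only in the tube. Its contact lift preserves $t$ along the tube, since the two Liouville forms agree there.

\begin{prop}\label{prop.tube}
For every tube there is a natural isomorphism $\psi_*S_k\pi^*\cong Z_B$.
\end{prop}

The point is that the right side depends neither on the tube nor on $P$.

\begin{proof}
Choose $R$ so small that the $\RR^k$-momentum of $\DD(\eta)$ is less than $\epsilon$, where $\eta$ is given by~\eqref{eqn.eta}. After contracting, $Q$ lies over $X_0$ and has $|t|<R$. Put $Q'=Q\boxtimes\DD(\zeta)$. This is a cobordism from the empty set to two copies of $Q$.

Consider the cobordism $\pi^*Q\boxtimes\DD(\eta)$. Its part over $|b|<2$ lies over $U$, so we may apply $\psi$ to it. Over $1\leq|b|<2$ we have $\eta=\zeta$, so there it is the product of $\pi^*Q'$ with the zero section. Hence $\psi$ carries this portion onto the part of $Q'\times B$ lying in the corresponding shell of the tube.

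We may therefore glue
\[
\psi\big((\pi^*Q\boxtimes\DD(\eta))|_{|b|<2}\big)\quad\text{to}\quad(Q'\times B)\setminus\{|b|\leq1\}
\]
along the shell. The union is embedded, because the second piece lies over $X\times B$, which $\psi(U)$ meets only in the tube. The primitives agree on the overlap. So do the gradings and Pin structures, by the condition on parallelizations.

We obtain a cobordism from $\psi_*S_k\pi^*Q$ to the union of $Z_BQ$ with its translate by $2R$. It is constant near the stop, since $\eta=1$ near $b=0$. Exactly as in Lemma~\ref{lemma.thicken}, it is a natural equivalence, and the upper copy can be discarded.
\end{proof}

\begin{corollary}\label{cor.pullback}
The functor $\pi^*$ is faithful and admissible.
\end{corollary}

\begin{proof}
Let $B$ be a torus of large dimension $N$. The space of embeddings $G\times\RR^k\to\RR^N$, equipped with a homotopy between the two parallelizations, is as highly connected as we like for large $N$. So there is a tube for $P$. There is also a constant tube for the trivial group; call its marked embedding $j$. Two applications of Proposition~\ref{prop.tube} give
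\[
\psi_*S_k\pi^*\cong Z_B\cong j_*S_N.
\]
The projection to $X$ lets us apply Lemma~\ref{lemma.retract} to $j$. So the right side is faithful, and hence $\pi^*$ is faithful.

A Darboux ball about $x_0$ gives a marked embedding $\CC^n\times T^*G\dashrightarrow\hat X$. If $D$ is a small linking disk, then $\pi^*D$ is the image of $Z_GD$ under it. By Proposition~\ref{prop.tube} for a constant tube, and Lemma~\ref{lemma.thicken}, $Z_GD$ is isomorphic to a linking disk.
\end{proof}

\subsection{Moving to Euclidean space}

\begin{prop}\label{prop.faithful}
For every marked $X$ there is a faithful functor $\cC(X)\to\ho\lag(pt)$ which commutes with products by $\lag(pt)$ and sends the linking disk to a shift of the point.
\end{prop}

\begin{proof}
\emph{Step 1: trivializing the tangent bundle.} Let $P$ be the bundle of unitary frames of $X$ that are compatible with the trivialization of $(\det_\CC TX)^{\otimes2}$. Then $T\hat X$ is trivial. By Corollary~\ref{cor.pullback} we may replace $X$ by $\hat X$.

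\emph{Step 2: re-embedding.} Apply Lemma~\ref{lemma.embed} with Euclidean target, and replace $X$ by $X\times\CC^m$ using Lemma~\ref{lemma.thicken}. We now have a marked embedding $e:X\dashrightarrow\CC^n$. We claim that $e_*$ is faithful.

Let $X_0$ be a Liouville domain in the domain of $e$, and let
\[
B=\del(X_0\times[0,1])\times S^1 .
\]
This manifold is closed and parallelizable. There are based maps $\sigma:X_0\to B$ and $\rho:B\to X_0$ with $\rho\sigma$ based homotopic to the identity, and we may take $\sigma$ constant near $A$. A tubular neighborhood of the graph of $\sigma$ is a tube for the trivial group. By Proposition~\ref{prop.tube},
\[
Z_Be_*\cong(e\times\id)_*Z_B\cong f_*S_k,\qquad f=(e\times\id)\circ\psi:X\times\CC^k\dashrightarrow\CC^n\times T^*B.
\]
We have $f(x,0)=(e(x),\sigma(x))$. So projection to $B$ followed by $\rho$ is a left homotopy inverse to $f$. All the tangent bundles involved are trivial. By Lemma~\ref{lemma.retract} $f_*$ is faithful, and the claim follows.

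\emph{Step 3: the point.} By Lemma~\ref{lemma.thicken} we have $\cC(\CC^n)\simeq\cC(pt)$. The inclusion $\HH\subset\CC$ and (L4) give a functor $\cC(pt)\to\ho\lag(pt)$, which sends the linking disk $\Upsilon$ to the point. It remains to show that this functor is faithful.

Suppose two morphisms $Q_0,Q_1$ in $\HH$ are homotopic in $\CC$. Then $\Upsilon\times Q_0$ and $\Upsilon\times Q_1$ are homotopic in $\HH\times\CC$. For $0\leq s\leq\pi/2$, the rotations
\[
(z_1,z_2)\mapsto(z_1\cos s+z_2\sin s,\ -z_1\sin s+z_2\cos s)
\]
preserve $\ell\times\ell$ and carry $\HH\times\HH$ into $\HH\times\CC$. So $Q_0\times(-\Upsilon)$ and $Q_1\times(-\Upsilon)$ are homotopic in $\HH\times\CC$. By (L4), $Q_0$ and $Q_1$ are homotopic in $\HH$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem.local}}

\begin{proof}[Proof of Theorem~\ref{theorem.local}]
After a Liouville deformation, $W$ is the boundary connected sum of itself with $\CC^n$, and $\fu$ is the boundary of a Lagrangian plane $A\subset\CC^n$. This plane is a marking. The linking disk $D$ is obtained by rotating $A$ slightly against the Reeb flow, away from the connecting handle.

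Give $W\times\CC$ the product stop $\fg$, and let $\ff=\del_\infty(A\times\ell)\subset\fg$. The composite
\[
\ho\lag(W,\fu)\xrightarrow{\ \times\Upsilon\ }\cC(W)\longrightarrow\ho\lag(W\times\CC,\ff)
\]
is the equivalence (L4) followed by the change of stop from $\fg$ to $\ff$. The brane $D\times\Upsilon$ is a linking disk in $\cC(W)$. In the complement of $\fg$, it is isotopic to a slight negative rotation of the plane $A\times\ell$. Rotating back shows that this plane is stopped in front. By Proposition~\ref{prop.change}, the composite is bijective on graded endomorphisms of $D$. Hence the first functor is injective on them.

Combining this with Proposition~\ref{prop.faithful}, we obtain maps
\[
\pi_i\cL\xrightarrow{\ D\times-\ }[D[i],D]\longrightarrow\pi_i\cL
\]
of which the second is injective. The functors used commute with products and send $D$ to a shift of the point, so the composite is bijective. Thus the second map is also surjective, and the first is bijective. The theorem follows from (L3) and the five lemma.
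\end{proof}

\begin{corollary}\label{cor.unknot}
The pair $(D,D)$ is good for the stop $\fu$.
\end{corollary}

\begin{proof}
By Theorem~\ref{theorem.local}, $\Cob^*(D,D;\ZZ)=HF^*(pt)=\ZZ$, generated by the identity. Rotating $D$ toward $A$ is a cofinal wrapping, and the rotated plane meets $D$ in one point. So $HW^*(D,D)=\ZZ$, also generated by the identity.
\end{proof}

\section{From small disks to all branes}

By (L4), we may stabilize $(M,\ff)$ to a stopped Liouville manifold $X$ containing both branes of Theorem~\ref{theorem.main}. We stabilize once more by multiplying with $\Upsilon$. So for the proof we assume that
\[
W=X\times\CC,\qquad K,L\subset S(X\times\RR),
\]
and we write $\ff$ for the product stop on $W$. It contains $\sk(X)\times\{0\}\subset X\times\RR$.

\subsection{Pairs that do not wrap}

Call a brane in $W$ \emph{collapsible} if, ignoring stops, it is Hamiltonian isotopic to a brane in $S(X\times\RR)$.

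\begin{lemma}\label{lemma.collapse}
Let $\Sigma\subset\del_\infty W$ be a closed Legendrian disjoint from $\ff$. In $\lag(W,\Sigma)$, every collapsible brane is an iterated cone of linking disks of $\Sigma$.
\end{lemma}

\begin{proof}
Move the brane into $S(X\times\RR)$ and apply the contraction~\eqref{eqn.contraction}. Eventually it lies over a neighborhood of $\sk(X)\times\{0\}$ that misses $\Sigma$. It is then zero by (L1). After a perturbation, the isotopy crosses $\Sigma$ finitely many times, transversally and at one point each time. Apply (L2) and (L5).
\end{proof}

Let $K_t$, $0\le t\le1$, be a very short positive isotopy of $K$. Put $\Sigma=\del_\infty K_1$ and $\fg=\ff\cup\Sigma$.

\begin{prop}\label{prop.unwrapped}
For every collapsible brane $N$ that avoids $\fg$, the pair $(K,N)$ is good for $\fg$.
\end{prop}

\begin{proof}
The brane $K$ is stopped in front for $\Sigma\subset\fg$. By Lemma~\ref{lemma.good}(2), we may replace $\fg$ by $\Sigma$. By Lemmas~\ref{lemma.collapse} and~\ref{lemma.good}(1), we may then replace $N$ by a small linking disk $\Delta$ of $\Sigma$.

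Let $\fu$ be a very short negative pushoff of $\del_\infty\Delta$. It is a standard unknot, disjoint from $\Sigma$ and $\ff$. Choose $t<1$ so that $\del_\infty K_s$ misses $\fu$ for all $s\in[t,1]$. Replace $K$ by $K_t$, which is equivalent to it for the stop $\Sigma$.

Now $K_t$ is stopped in front for $\Sigma\subset\Sigma\cup\fu$, and $\Delta$ is stopped behind for $\fu\subset\Sigma\cup\fu$. Two applications of Lemma~\ref{lemma.good}(2) reduce us to showing that $(K_t,\Delta)$ is good for $\fu$.

Both branes are collapsible. So both are iterated cones of the linking disk of $\fu$, and Corollary~\ref{cor.unknot} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem.main}}

\begin{proof}[Proof of Theorem~\ref{theorem.main}]
We must show that $(K,L)$ is good for $\ff$. Every brane isotopic to $L$ is collapsible, and we choose all isotopies generically with respect to $\Sigma$. If $\Gamma:L\to L'$ is the suspension of a negative isotopy in the complement of $\ff$, then $\Gamma$ is a morphism for $\fg$ and an equivalence for $\ff$. By Proposition~\ref{prop.functor}(d), $\Phi(\Gamma)$ is the continuation element up to signs.

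\emph{Surjectivity.} Let $\alpha\in HW^*_\ff(K,L)$. By (W1), there is such a $\Gamma$ for which $\Phi(\Gamma)\alpha$ comes from $HF^*(K,L')$, and hence from $HW^*_\fg(K,L')$. By Proposition~\ref{prop.unwrapped}, $\Phi(\Gamma)\alpha$ is in the image of $\Theta$. Since $\Gamma$ is invertible for $\ff$, so is $\alpha$.

\emph{Injectivity.} Let $\xi=(Q,c)$ satisfy $\Theta(\xi)=0$. By Lemma~\ref{lemma.shear}, after composing with an equivalence that moves $L$, we may assume that $Q$ is positive and that $L$ avoids $\fg$. Then $(Q,c)$ also defines a class $\tilde\xi$ for the stop $\fg$, which lifts $\xi$.

By (W1), $\Theta(\tilde\xi)$ lies in $HW^*_\fg(K,L)=HF^*(K_t,L)$ for $t$ near $1$. It vanishes in $HW^*_\ff(K,L)$. So by (W1) again, it is killed by the continuation map of a negative isotopy of $L$ in the complement of $\ff$. If $\Gamma$ is the suspension of this isotopy, then $\Theta(\Gamma\circ\tilde\xi)=0$.

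By Proposition~\ref{prop.unwrapped}, $\Gamma\circ\tilde\xi=0$. Therefore $\Gamma\circ\xi=0$. Since $\Gamma$ is invertible for $\ff$, we conclude that $\xi=0$.
\end{proof}

\subsection{The form of the conjecture}\label{section.last}

For general stops, one cannot replace $\cW^\diamond$ by $\cW$.

\begin{example}
Let $M=T^*S^1$ and $\ff=\del_\infty M$. Every nonempty object of $\cW(M,\ff)$ is a closed exact curve, so it is isotopic to the zero section. After the stop is removed, it becomes a shift of one of the modules $\ZZ[z^{\pm1}]/(z\pm1)$ over the wrapped Floer algebra of a fiber.

On the other hand, take a curve in $S^1\times\RR^2$ which covers $S^1$ three times. Its conormal is an object of $\lag(M,\ff)$, and it becomes a shift of one of the modules $\ZZ[z^{\pm1}]/(z^3\pm1)$. Neither is supported on $\{z^2=1\}$. So this object is not split-generated by $\cW(M,\ff)$.
\end{example}

What remains of~\eqref{eqn.conjecture} is a matter of coherence. Suppose that the action (L3) is lifted to a symmetric monoidal action of $\infty$-categories, and that $\Phi$ is lifted to an exact $\cL$-linear functor. Theorem~\ref{theorem.main} then says that the induced functor from $\lag(M,\ff)\otimes_\cL\ZZ$ is fully faithful. Its image generates $\cW^\diamond(M,\ff)$, and under the hypotheses of Corollary~\ref{cor.weinstein} it generates $\cW(M,\ff)$.

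\begin{thebibliography}{GPS24b}

\bibitem[BC13]{BC1} P.~Biran and O.~Cornea, \emph{Lagrangian cobordism. I}, J. Amer. Math. Soc. \textbf{26} (2013).

\bibitem[BC14]{BC2} P.~Biran and O.~Cornea, \emph{Lagrangian cobordism and Fukaya categories}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem[GPS20]{GPS1} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Covariantly functorial wrapped Floer theory on Liouville sectors}, Publ. Math. IH\'ES \textbf{131} (2020).

\bibitem[GPS24a]{GPS2} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem[GPS24b]{GPS3} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. \textbf{199} (2024).

\bibitem[Got82]{Gotay} M.~Gotay, \emph{On coisotropic imbeddings of presymplectic manifolds}, Proc. Amer. Math. Soc. \textbf{84} (1982).

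\bibitem[Gui19]{Guillermou} S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, arXiv:1905.07341.

\bibitem[NS20]{NS} D.~Nadler and V.~Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem[NT20]{NT} D.~Nadler and H.~L.~Tanaka, \emph{A stable $\infty$-category of Lagrangian cobordisms}, Adv. Math. \textbf{366} (2020), arXiv:1109.4835.

\bibitem[She21]{Shende} V.~Shende, \emph{Microlocal category for Weinstein manifolds via the h-principle}, Publ. Res. Inst. Math. Sci. \textbf{57} (2021).

\bibitem[Tan16a]{T-pairing} H.~L.~Tanaka, \emph{The Fukaya category pairs with Lagrangian cobordisms}, arXiv:1607.04976.

\bibitem[Tan16b]{T-exact} H.~L.~Tanaka, \emph{The Fukaya category pairs with Lagrangian cobordisms exactly}, arXiv:1609.08400.

\bibitem[Tan18a]{T-surgery} H.~L.~Tanaka, \emph{Surgery induces exact sequences in Lagrangian cobordisms}, arXiv:1805.07424.

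\bibitem[Tan18b]{T-generation} H.~L.~Tanaka, \emph{Generation for Lagrangian cobordisms in Weinstein manifolds}, arXiv:1810.10605.

\bibitem[Tis77]{Tischler} D.~Tischler, \emph{Closed 2-forms and an embedding theorem for symplectic manifolds}, J. Differential Geom. \textbf{12} (1977).

\bibitem[War26]{Ward} A.~Ward, \emph{A Weinstein manifold without any spherical Fukaya category}, arXiv:2611.24930.

\end{thebibliography}

\end{document}
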